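\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\Bern}{\mathsf{Bern}}
\newcommand{\SP}{\mathsf{SP}}
\newcommand{\Par}{\mathsf{Par}}
\newcommand{\Unif}{\mathsf{Unif}}
\newcommand{\TV}{\mathsf{TV}}

\begin{document}

\title{Adversarially robust clustering near the statistical threshold is at least as hard as learning sparse parities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the clustering of a Gaussian mixture to which an adversary has added outliers. Let $\alpha$ be the proportion of the smallest cluster. A centroid separation of order $\sqrt{\log(1/\alpha)}$ is statistically sufficient, even when the outliers outnumber that cluster, but the known algorithms for this regime take quasi-polynomial time. Lower bounds were available for restricted models, such as statistical queries. We give a reduction that applies to every algorithm and every polynomial sample size. Take two identity-covariance Gaussian clusters at separation $(\log(1/\alpha))^{1/2+o(1)}$, with a proportion $\alpha^{1-\eta}$ of outliers for any fixed $\eta>0$. If a polynomial-time algorithm mislabels fewer points than the constant labeling, then noisy $s$-sparse parities and $s$-juntas on $p$ variables can be learned in time $O(p^C)$, with $C$ independent of $s$. The same conclusion follows from a polynomial-time algorithm for list-decodable Gaussian mean estimation with the optimal error. The proof composes noisy parities along a tree. This produces a distribution that is computationally indistinguishable from a standard Gaussian and yet contains a distant Gaussian cluster.
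\end{abstract}

\section{Introduction}

\subsection{Problem}

A robust clustering method should be fast, should tolerate many outliers, and should work as soon as the clusters are far enough apart to be distinguished. This paper shows that, under a classical conjecture in learning theory, these three goals are incompatible.

Consider $n$ points from a sub-Gaussian mixture in $\R^d$ with unit noise level. Let $\Delta$ be the minimum distance between centroids and let the smallest cluster have $\alpha n$ points. Without outliers, the optimal mislabeling rate is $\exp\{-(1+o(1))\Delta^2/8\}$ \cite{LZ16}. Jana, Yang and Kulkarni \cite{JYK} showed that a Lloyd-type iteration with coordinatewise medians keeps this rate after an adversary adds $n^{\out}<\alpha n$ points. Their method is fast, but it needs a warm start and $\Delta\gg\sqrt{d/\alpha}$. They ask how far such requirements can be relaxed. They also point out that $\alpha n$ is a natural breakdown point, because that many outliers can imitate a cluster.

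Statistically, neither restriction is essential. A spurious cluster does no harm if we count errors only on the genuine points, or if we may output a list of centroids. A separation of order $\sqrt{\log(1/\alpha)}$ then suffices in every dimension, well beyond the breakdown point. The known algorithms that reach this separation take time $(d/\alpha)^{O(\log(1/\alpha))}$ \cite{KSS18,Dm24}. We ask whether polynomial time is possible.

Our contributions are as follows.
\begin{itemize}
\item We show that learning sparse parities with noise reduces to robust clustering at separation $(\log(1/\alpha))^{1/2+o(1)}$. The reduction uses only two Gaussian clusters with identity covariance, one of whose centroids is known. It needs only $\alpha^{1-\eta}n$ outliers, for an arbitrarily small $\eta>0$. It applies to any algorithm that improves on the constant labeling.
\item We prove the same hardness for centroid estimation, even when the algorithm may output a list of any polynomial length. In particular, optimal list-decodable mean estimation for $\calN(\theta,I_d)$ is at least as hard as learning juntas.
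\item For sub-Gaussian noise, we prove hardness already for constant $\alpha$. This excludes running times $f(\alpha)\,d^{O(1)}$ for every function $f$.
\end{itemize}

Section~\ref{sec:stat} defines the model and shows that the problem is statistically easy. Section~\ref{sec:method} constructs the hard distribution. Section~\ref{sec:main} states the lower bounds, and Section~\ref{sec:sketch} outlines their proofs. Complete proofs are in the appendices.

\begin{remark}[Scope]
Our results are conditional, and they fall short of a full characterization in two ways. First, statistical query bounds suggest that hardness persists up to separation $\alpha^{-o(1)}$, whereas we reach $(\log(1/\alpha))^{1/2+o(1)}$. This excludes the statistical threshold, multiplied by any constant or any power of $\log\log(1/\alpha)$, but it does not locate the computational threshold. Second, our outliers exceed the smallest cluster by a factor $\alpha^{-\eta}$. We prove no lower bound for $n^{\out}<\alpha n$.
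\end{remark}

\subsection{Related works}

Exponential mislabeling rates under contamination are studied in \cite{JYK,JFK25}. For spherical Gaussian mixtures without outliers, polynomial time suffices at separation $(\log(1/\alpha))^{1/2+c}$ for every fixed $c>0$ \cite{LL22}. It also suffices at separation $O(\sqrt{\log(1/\alpha)})$ when the distances between centroids are comparable \cite{DK24}.

When outliers outnumber a cluster, estimating its centroid is the list-decodable mean estimation problem of \cite{CSV17}. For Gaussian inliers the optimal error is of order $\sqrt{\log(1/\alpha)}$ \cite{DKS18}. Error $O_t(\alpha^{-1/t})$ is achievable in time $(d/\alpha)^{O(t)}$, and the optimal error in quasi-polynomial time \cite{DKS18,KSS18}. These guarantees extend to all sub-Gaussian inliers \cite{DHPT25}. Dmitriev et al.\ \cite{Dm24} study mixtures in which outliers overwhelm the small clusters, which is the setting closest to ours.

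The closest lower bound is the statistical query bound of Diakonikolas, Kane and Stewart \cite{DKS18}, which builds on \cite{DKS17}. Related bounds hold for sum-of-squares programs \cite{DKPP24} and polynomial threshold tests \cite{DKLP25}. They are quantitatively stronger than ours, but each concerns one class of algorithms. Predictions from restricted classes can fail for robust estimation problems \cite{JV26}.

Known reductions address different questions. Hopkins and Li \cite{HL19} use small-set expansion to study bounded-moment and resilient distributions, not Gaussian inliers. Reductions from planted clique and its variants \cite{MW15,BBH18,BB20} give gaps in sample size, which close once the sample is a large enough polynomial. Reductions from learning with errors (LWE) \cite{BRST21,GVV22} give hard Gaussian mixtures whose components are very thin and close in Euclidean distance. We know of no earlier reduction that excludes the optimal separation in our problem for all polynomial sample sizes.

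Our starting point is the problem of learning sparse parities with noise. The hardness of this problem and of learning juntas has been studied since \cite{BFKL93}; see \cite{MOS04,FGKP09,Val15}. Vardi \cite{Var26} recently derived hardness results for juntas from subexponential LWE. We do not use that work and make no claim under LWE.

Several of our ingredients are borrowed. Klivans and Kothari \cite{KK14} embedded sparse parities in Gaussian space. Maps from bits to Gaussians appear in \cite{MW15,BBH18}. Hiding a small set of low entropy inside a pseudorandom string is the idea behind \cite{ABW10}, where the hiding is an assumption. Our tree resembles code concatenation \cite{For66}, and we analyze it by a hybrid argument as in \cite{GGM86}. The new step is a composition that increases the distance of the hidden cluster, relative to its weight, with almost no increase in dimension.

\section{Labeling beyond the breakdown point is statistically easy}\label{sec:stat}

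The clean data are
\begin{equation}\label{eq:model}
Y_i=\theta_{z_i}+w_i,\qquad w_i\overset{iid}{\sim}\calN(0,I_d),\qquad i=1,\dots,n.
\end{equation}
Here $z_i\in\{1,2\}$, and exactly $n_2=\lceil\alpha n\rceil$ labels equal $2$. The centroid $\theta_1=0$ is known. The centroid $\theta_2=\theta$ is unknown and satisfies $\|\theta\|_2\ge\Delta$. An adversary inspects the data and adds $n^{\out}$ points. The algorithm receives $n,\alpha,\Delta$ and all the points in uniformly random order, and it labels every point. As in \cite{JYK}, the loss counts only clean points:
\[
\ell(\hat z,z)=\frac1n\sum_{i=1}^n\one\{\hat z_i\ne z_i\}.
\]
The constant labeling $\hat z\equiv1$ has loss $n_2/n$. We call a labeling \emph{nontrivial} if its loss is strictly smaller than $n_2/n$.

\begin{theorem}\label{thm:stat}
Suppose that $n^{\out}\le n$. There is an estimator which, with probability at least $1-2/n$, satisfies
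\[
\ell(\hat z,z)\le C\Big(e^{-\Delta^2/16}+\sqrt{d\log n/n}\Big),
\]
where $C$ is an absolute constant. The same holds if the noise vectors are independent, identically distributed within each cluster, and sub-Gaussian with parameter $1$.
\end{theorem}

In particular, $\Delta^2\ge32\log(1/\alpha)$ and $n/\log n\ge d/\alpha^4$ give loss $O(\alpha^2)$. This elementary benchmark is proved in Appendix~\ref{app:stat}. The estimator searches over all halfspaces and is not efficient.

\section{Methodology}\label{sec:method}

\noindent\textbf{Notation:} We write $[r]=\{1,\dots,r\}$, $\varphi$ for the standard normal density, and $\log$ for the natural logarithm. The all-ones vector is $\one$. Algorithms are randomized and use real arithmetic. All our samplers use rejection sampling with acceptance probability at least $1/2$, so truncating them causes only negligible errors.

Fix an integer $s\ge2$ and $\rho\in(0,1)$, and set
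\[
r=s+1,\qquad \beta=r-\log_2(1+\rho).
\]
Note that $2\le r-1<\beta<r$.

\emph{A small gain from one parity.} Let $P$ be the law on $\{\pm1\}^r$ with mass function $2^{-r}(1+\rho\prod_a\omega_a)$. For an integer $b\ge1$, draw $b$ independent vectors from $P$. Record, for each $a\in[r]$, whether coordinate $a$ equals $+1$ in all of them. Call the resulting law on $\{0,1\}^r$ $P_b$. Its marginals are $\Bern(2^{-b})$, and
\begin{equation}\label{eq:gain}
P_b(\one)=\big((1+\rho)2^{-r}\big)^b=2^{-\beta b}.
\end{equation}
Independent bits would give $2^{-rb}$. The construction compounds the difference between $\beta$ and $r$.

\emph{Splitting a rare bit.} Given integers $b_0,L\ge1$, define $b_h=\lceil\beta b_{h-1}\rceil$ for $1\le h\le L$, and $q_h=2^{-b_h}$ for $0\le h\le L$. Since $\beta\ge2$, we have $b_h+1\le\beta(b_{h-1}+1)$, and therefore
\begin{equation}\label{eq:bL}
b_L\le\beta^L(b_0+1).
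\end{equation}
By \eqref{eq:gain}, $q_h\le P_{b_{h-1}}(\one)$. We can therefore define a Markov kernel $\Gamma_h$ from $\{0,1\}$ to $\{0,1\}^r$ by
\[
\Gamma_h(1)=\delta_{\one},\qquad \Gamma_h(0)=\frac{P_{b_{h-1}}-q_h\delta_{\one}}{1-q_h}.
\]
It sends $1$ to $\one$, and it sends the law $\Bern(q_h)$ to $P_{b_{h-1}}$.

\emph{From bits to real numbers.} Let $\nu_1\le2^{b_0-1}\varphi$ be a probability density, to be chosen later. Define the density $\nu_0$ by
\begin{equation}\label{eq:nu}
q_0\nu_1+(1-q_0)\nu_0=\varphi.
\end{equation}

\emph{The hard distribution.} Let $V_j=[r]^j$ be the set of nodes at depth $j$ of the $r$-ary tree. The children of $u$ are $u1,\dots,ur$. For an integer $p\ge2$, put
\[
p_j=1+j(p-1),\qquad m=r^L,\qquad d=m\,p_L.
\]
We index the coordinates of $\R^d$ by $V_L\times[p_L]$. A \emph{key} $\kappa\in[p_L]^{V_L}$ selects one hidden coordinate $(u,\kappa_u)$ for each leaf $u$. Let $\theta_\kappa$ be the indicator vector of the hidden coordinates, so that $\|\theta_\kappa\|_2=\sqrt m$. Algorithm~\ref{alg} defines a law $Q_\kappa$ on $\R^d$.

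\begin{algorithm}[t]
\caption{Sampling from $Q_\kappa$}\label{alg}
\textbf{Input:} a key $\kappa$.
\begin{algorithmic}[1]
\State Draw the root bit $Z_\emptyset\sim\Bern(q_L)$.
\State For $j=0,\dots,L-1$ and independently for $u\in V_j$, draw $(Z_{u1},\dots,Z_{ur})\sim\Gamma_{L-j}(Z_u)$.
\State Set $X(u,\kappa_u)=Z_u$ for $u\in V_L$. Fill the other entries of $X$ with independent $\Bern(q_0)$ bits.
\State Replace each entry $x$ of $X$ by an independent draw from $\nu_x$.
\end{algorithmic}
\textbf{Output:} the resulting vector in $\R^d$.
\end{algorithm}

If the root bit equals $1$, then so do all the leaf bits. This event has probability $q_L$, and on it all $m$ hidden coordinates are drawn from $\nu_1$. These draws will form the small cluster. Its squared distance from the origin grows like $r^L$, while the logarithm of its inverse weight grows only like $\beta^L$.

\section{Main results}\label{sec:main}

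\subsection{Sparse parities and juntas}

In the problem $\SP(s,\rho)$ there is an unknown set $S\subseteq[p]$ of size $s$. The algorithm may draw independent examples $(x,y)$, where $x$ is uniform on $\{\pm1\}^p$ and
\[
y=\xi\prod_{i\in S}x_i .
\]
The noise $\xi\in\{\pm1\}$ is independent of $x$ and has mean $\rho$. The algorithm must output $S$ with probability at least $2/3$. An \emph{$s$-junta} is a function $\{\pm1\}^p\to\{\pm1\}$ that depends on at most $s$ coordinates. Learning it means recovering it from noiseless uniform examples.

The best known algorithms for both problems take time $p^{\Theta(s)}$ \cite{MOS04,Val15}, and this is conjectured to be necessary. We need only the following weak form of the conjecture.

\medskip
\noindent\textbf{Sparse parity conjecture.} \emph{For every $C$ there are $s$ and $\rho$ such that $\SP(s,\rho)$ cannot be solved in time $O(p^C)$.}
\medskip

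The conjecture holds unless there is one exponent $C$ such that, for every fixed $s$, $s$-juntas can be learned in time $O(p^C)$. This implication is due to \cite{FGKP09}, and we include a proof as Lemma~\ref{lem:junta}.

Throughout this section we fix $s\ge2$, $\rho\in(0,1)$, $\eta\in(0,1/2]$ and $A\ge1$. Implied constants may depend on them. We set
\begin{equation}\label{eq:c}
c=\frac{\rho}{4(s+1)\log(s+1)}.
\end{equation}
An \emph{admissible instance} is an instance of \eqref{eq:model} with
\begin{equation}\label{eq:adm}
\|\theta\|_2\ge\big(\log(1/\alpha)\big)^{1/2+c},\qquad n^{\out}\le\alpha^{1-\eta}n .
\end{equation}
A clustering algorithm may choose its own sample size $n=n(d,\alpha)\ge\alpha^{-2}$. Its running time includes computing $n$ and reading the data.

\subsection{Lower bounds for the mislabeling proportion}

\begin{theorem}\label{thm:main}
Suppose that an algorithm runs in time $(d/\alpha)^A$ and, for all sufficiently small $\alpha$ and all $d$, outputs a nontrivial labeling with probability at least $1/10$ on every admissible instance. Then $\SP(s,\rho)$ can be solved in time $O(p^{2A+5})$.
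\end{theorem}

The exponent $2A+5$ does not depend on $s$ or $\rho$. A separation $(\log(1/\alpha))^{1/2+o(1)}$ is eventually smaller than $(\log(1/\alpha))^{1/2+c}$ for every $c>0$. Applying the theorem to each pair $(s,\rho)$ therefore gives the following.

\begin{corollary}\label{cor:main}
Assume the sparse parity conjecture. Let $\Delta(\alpha)\le(\log(1/\alpha))^{1/2+o(1)}$ as $\alpha\to0$. No algorithm with running time polynomial in $d/\alpha$ outputs a nontrivial labeling with probability $1/10$ on all instances of \eqref{eq:model} with $\|\theta\|_2\ge\Delta(\alpha)$ and $n^{\out}\le\alpha^{1-\eta}n$.
\end{corollary}

Compare this with Theorem~\ref{thm:stat} at $\Delta^2=K\log(1/\alpha)$, for any large constant $K$. With polynomially many samples, the loss $O(\alpha^{K/16})$ is statistically attainable. An efficient algorithm cannot get below $\alpha$.

\begin{remark}[Dependence on the exponent]
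Suppose that $\SP(s,1/2)$ requires time $p^{\Omega(s)}$. Then Theorem~\ref{thm:main} shows that separation $(\log(1/\alpha))^{1/2+c}$ requires time $(d/\alpha)^{\Omega(1/(c\log(1/c)))}$ for small $c$.
\end{remark}

\begin{remark}[The adversary]
Our outliers are generated independently of the clean data, so the lower bound does not use the adversary's adaptivity. It also holds if the loss is minimized over the two permutations of the labels. Indeed, for a nontrivial labeling the correct permutation is the one that gives label $1$ to most points.
\end{remark}

The proof of Theorem~\ref{thm:main} takes $\alpha$ roughly equal to $1/d$. If the small cluster may have a slightly different covariance, then $\alpha$ can be a constant.

\begin{theorem}\label{thm:fixed}
Modify \eqref{eq:model} so that the noise in cluster $2$ is $\calN(0,\Sigma)$ for an unknown $\Sigma$ with $\frac12I_d\preceq\Sigma\preceq I_d$. There is $\alpha_0=\alpha_0(s,\rho,\eta)>0$ with the following property. Suppose that, for some fixed $\alpha\le\alpha_0$, an algorithm runs in time $O(d^A)$ and outputs a nontrivial labeling with probability at least $1/10$ on every admissible instance. Then $\SP(s,\rho)$ can be solved in time $O(p^{A+5})$.
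\end{theorem}

This noise is sub-Gaussian with parameter $1$. Under the conjecture, Theorem~\ref{thm:fixed} therefore excludes every running time $f(\alpha)\,d^{O(1)}$ for sub-Gaussian clustering at the separation and outlier level of Corollary~\ref{cor:main}.

\subsection{Lower bounds for centroid estimation}

\begin{theorem}\label{thm:centroid}
Consider the identity-covariance model \eqref{eq:model}. Suppose that an algorithm runs in time $(d/\alpha)^A$ and outputs a list of vectors. Suppose that, for all sufficiently small $\alpha$, all $d$ and every admissible instance, the list contains with probability at least $1/10$ a vector $\hat\theta$ such that $\|\hat\theta-\theta\|_2\le\|\theta\|_2/2$. Then $\SP(s,\rho)$ can be solved in time $O(p^{2A+5})$.
\end{theorem}

In list-decodable Gaussian mean estimation, at least an $\alpha$ fraction of the points are independent draws from $\calN(\theta,I_d)$, and the others are arbitrary. The goal is a list that contains a point close to $\theta$. Every admissible instance is an instance of this problem with inlier fraction at least $\alpha/2$. Moreover, $(\log(2/\alpha))^{1/2+o(1)}\le\|\theta\|_2/2$ for small $\alpha$. Theorem~\ref{thm:centroid} thus has the following consequence.

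\begin{corollary}\label{cor:list}
Assume the sparse parity conjecture. No algorithm with polynomial sample size and running time solves list-decodable mean estimation for $\calN(\theta,I_d)$ with error $(\log(1/\alpha))^{1/2+o(1)}$, whatever its list size. In particular, the optimal error $O(\sqrt{\log(1/\alpha)})$ is not attainable in polynomial time.
\end{corollary}

\section{Proof sketch of the main results}\label{sec:sketch}

The proofs rest on two lemmas. The first says that $Q_\kappa$ looks like a standard Gaussian to efficient tests. We write $\tilde O$ to hide factors polynomial in $\log p$, $L$ and $b_L$.

\begin{lemma}\label{lem:pseudo}
Let $\nu_1$ be either of the two densities used in Appendix~\ref{app:main}. Suppose that a test takes $N$ vectors in $\R^d$ and runs in time $T$. Suppose that it accepts $N$ independent draws from $Q_\kappa$, for a uniformly random key $\kappa$, with probability at least $1/20$ more than it accepts $N$ independent draws from $\calN(0,I_d)$. Then $\SP(s,\rho)$ can be solved in time $\tilde O\big(p\,d^2(T+Nd)\big)$.
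\end{lemma}

The difficulty is that the parities in the tree depend on one another. To add a level, a reduction must apply $\Gamma_h$ to the hidden bits of the previous level, and it does not know where they are. We apply $\Gamma_h$ to \emph{every} bit instead, and we scatter the outputs by fresh secret injections. Each bit that is not hidden then creates an unwanted parity. However, its input is independent of everything else, and each of its $r$ outputs has $p$ equally likely positions even when all other positions are revealed. It is therefore a fresh instance of the sparse parity problem, and it can be replaced by independent bits. We remove the unwanted parities one at a time. Each level adds only $p-1$ columns to the array, so $d$ remains nearly linear in $p$.

The second lemma finds an almost exactly Gaussian cluster inside $Q_\kappa$. The density $\varphi(x-1)$ is not bounded by a multiple of $\varphi(x)$, so we cap the likelihood ratio and pay for the cap in the weight of the cluster.

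\begin{lemma}\label{lem:component}
Let $t\ge1$ and $B=2^{b_0-2}\ge me^t$. Let $\nu_1$ be the density proportional to $\varphi(x)\min\{e^{x-1/2},B\}$. Then $\nu_1\le2^{b_0-1}\varphi$. Moreover, for every key $\kappa$ and every $v$ with $e^{1-tv}\le1/2$, there is a law $G$ such that
\[
Q_\kappa\ge\tfrac12\,q_Le^{-v}\,G,\qquad \TV\big(G,\calN(\theta_\kappa,I_d)\big)\le e^{1-tv}.
\]
\end{lemma}

To prove Theorem~\ref{thm:main}, we mix a small number of challenge vectors with many fresh Gaussian vectors and run the clustering algorithm. If the challenge vectors come from $Q_\kappa$, the data form an admissible instance. A nontrivial labeling then gives label $2$ mostly to challenge vectors. If the challenge vectors are Gaussian, they are exchangeable with the fresh ones, and no algorithm can single them out. This gives a test as in Lemma~\ref{lem:pseudo}.

\appendices

\section{Proof of Theorem~\ref{thm:stat}}\label{app:stat}

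Put $a=e^{-\Delta^2/8}+d\log n/n$. For a unit vector $u$, let $H_u=\{x:\langle x,u\rangle\ge\Delta/2\}$. Start with all labels equal to $1$. While some $H_u$ contains more than $\sqrt a\,n$ points with label $1$, give all its points label $2$. There are at most $2n$ points, so there are at most $2/\sqrt a$ rounds.

We use the relative Vapnik--Chervonenkis inequality \cite[Theorem 5.1]{BBL05} in the following form. For at most $n$ independent draws from a law $\mu$ on $\R^d$, with probability at least $1-1/n$, every halfspace $H$ contains at most $2n\mu(H)+C'd\log n$ of the draws. Apply it to the noise vectors of each cluster. By the sub-Gaussian tail bound, each $H_u$ then contains $O(an)$ noise vectors of each cluster.

It follows that each round mislabels $O(an)$ points of cluster $1$, for a total of $O(\sqrt a\,n)$. Now let $u=\theta/\|\theta\|_2$. A point of cluster $2$ outside $H_u$ has its noise vector in $H_{-u}$, so there are $O(an)$ such points. At termination, at most $\sqrt a\,n$ points inside $H_u$ have label $1$. The loss is thus $O(a+\sqrt a)$. Since the loss is at most $1$, it is $O(\sqrt a)$. \qed

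\section{Proof of Lemma~\ref{lem:pseudo} and Lemma~\ref{lem:component}}\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:pseudo}]
We consider two sources of examples $f\in\{\pm1\}^{r\times p}$. The source $\Unif$ returns uniform examples. The source $\Par$ draws $K\in[p]^r$ uniformly, once. It then returns independent examples in which $(f(a,K_a))_{a\in[r]}\sim P$ and all other entries are independent and uniform. We will build a test that distinguishes these sources and then apply Lemma~\ref{lem:search}.

\emph{Step 1: experiments.} A \emph{depth-$j$ array} is an element of $\{0,1\}^{V_j\times[p_j]}$. An \emph{experiment} draws a secret once and then outputs $N$ arrays, which are independent given the secret. For $0\le j\le L$ we define two experiments with depth-$j$ arrays.
\begin{itemize}
\item In $U_j$, all entries are independent $\Bern(q_{L-j})$ bits.
\item In $H_j$, the secret is a uniform $\kappa\in[p_j]^{V_j}$. For each array, run lines 1 and 2 of Algorithm~\ref{alg} down to depth $j$ and put $Z_u$ at position $(u,\kappa_u)$. The other entries are independent $\Bern(q_{L-j})$ bits.
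\end{itemize}
Since $p_0=1$, we have $H_0=U_0$. Line 4 of Algorithm~\ref{alg} turns $H_L$ into $N$ draws from $Q_\kappa$ with a uniform key. By \eqref{eq:nu}, it turns $U_L$ into $N$ draws from $\calN(0,I_d)$.

For $j<L$, the \emph{expansion} $\Psi_j$ turns a depth-$j$ experiment into a depth-$(j+1)$ experiment. It adds to the secret independent uniform injections $\pi_v:[p_j]\to[p_{j+1}]$, one for each $v\in V_{j+1}$. It then processes each array $X$ independently. For every position $(u,i)$ it draws $(y_1,\dots,y_r)\sim\Gamma_{L-j}(X(u,i))$ and writes $y_a$ at position $(ua,\pi_{ua}(i))$. It fills the unwritten positions with independent $\Bern(q_{L-j-1})$ bits.

Call two experiments \emph{adjacent} if there is a sampler that reads examples from a source, produces a specified one of the two experiments when the source is $\Par$, and produces the other when the source is $\Unif$. All the samplers below run in time $\tilde O(Nd)$.

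\emph{Step 2: removing the unwanted parities.} We claim that $\Psi_j(U_j)$ is joined to $U_{j+1}$, and $\Psi_j(H_j)$ to $H_{j+1}$, by a chain of at most $r^jp_j$ adjacencies.

Call every position $(u,i)$ \emph{free} in the case of $U_j$. In the case of $H_j$, call it free if $i\ne\kappa_u$. The number $M\le r^jp_j$ of free positions does not depend on $\kappa$. List them in lexicographic order. For $0\le l\le M$, let $F_l$ be the expanded experiment with one change: for each of the first $l$ free positions, the outputs $y_1,\dots,y_r$ are independent $\Bern(q_{L-j-1})$ bits.

Then $F_0$ is $\Psi_j(U_j)$ or $\Psi_j(H_j)$, respectively. In the first case $F_M=U_{j+1}$. In the second case, the only entries of $F_M$ that are not independent filler bits are those at the positions $(ua,\pi_{ua}(\kappa_u))$. They carry the tree bits at depth $j+1$, and the columns $\pi_{ua}(\kappa_u)$ are independent and uniform. Hence $F_M=H_{j+1}$.

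It remains to show that $F_{l-1}$ and $F_l$ are adjacent. The sampler draws $\kappa$ itself, if there is one, and so knows the $l$-th free position $(u,i)$. It also draws all values of all injections, except for the $r$ values $\pi_{ua}(i)$, $a\in[r]$. Let $J_a\subseteq[p_{j+1}]$ be the set of columns not yet used by $\pi_{ua}$. Then
\[
|J_a|=p_{j+1}-(p_j-1)=p .
\]
Given everything drawn so far, the missing values $\pi_{ua}(i)$ are independent and uniform on the sets $J_a$. Let $J=\bigcup_a\{ua\}\times J_a$.

The entries outside $J$ have the same law in $F_{l-1}$ and $F_l$. They do not depend on $X(u,i)$ or on the missing values, so the sampler can generate them. Because $(u,i)$ is free, the bit $X(u,i)$ is $\Bern(q_{L-j})$ and independent of the rest of $X$. Put $b=b_{L-j-1}$. In both experiments, the entries in $J$ are therefore independent of those outside $J$, and they have the following laws.
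\begin{itemize}
\item In $F_{l-1}$, the $r$ entries at the positions $(ua,\pi_{ua}(i))$ have law $P_b$. The others are independent $\Bern(2^{-b})$ bits.
\item In $F_l$, all of them are independent $\Bern(2^{-b})$ bits.
\end{itemize}
For each array, the sampler reads $b$ new examples. It writes $1$ in row $ua$, at the $k$-th column of $J_a$, exactly when $f(a,k)=+1$ in all $b$ examples. The source $\Par$ gives the first law, with $\pi_{ua}(i)$ equal to the $K_a$-th element of $J_a$. The source $\Unif$ gives the second. This proves the claim.

\emph{Step 3: the full chain.} Adjacency is preserved by further expansions, since the sampler can perform them itself. Write $\Psi_{\ge j}=\Psi_{L-1}\circ\dots\circ\Psi_j$. By Step 2, consecutive terms of
\[
H_L,\ \Psi_{\ge L-1}(H_{L-1}),\ \dots,\ \Psi_{\ge0}(H_0)=\Psi_{\ge0}(U_0),\ \dots,\ \Psi_{\ge L-1}(U_{L-1}),\ U_L
\]
are joined by chains of adjacencies. We obtain one chain $E_0=H_L,E_1,\dots,E_R=U_L$. As $r\ge3$, its length satisfies
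\[
R\le2\sum_{j<L}r^jp_j\le r^Lp_L=d .
\]
Let $e_l$ be the acceptance probability of the given test on $E_l$, after applying line 4 of Algorithm~\ref{alg}. By assumption, $e_0-e_R\ge1/20$.

Choose $l\in[R]$ uniformly. Run the sampler for the pair $(E_{l-1},E_l)$, apply line 4, and run the test. Output its answer if the sampler maps $\Par$ to $E_{l-1}$, and the opposite answer otherwise. In both cases, the acceptance probability under $\Par$ minus that under $\Unif$ equals $e_{l-1}-e_l$. Averaging over $l$ gives $(e_0-e_R)/R\ge1/(20d)$. The new test runs in time $\tilde O(T+Nd)$, and Lemma~\ref{lem:search} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:component}]
The normalizing constant $\int\varphi(x)\min\{e^{x-1/2},B\}\,dx$ is at most $1$. It is at least $\int\min\{\varphi(x-1),\varphi(x)\}\,dx>1/2$. Hence $\nu_1\le2B\varphi=2^{b_0-1}\varphi$, and
\[
\nu_1(x)\ge\varphi(x-1)\exp\{-(x-\tfrac12-\log B)_+\}.
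\]
Let $\varphi_\kappa$ be the density of $\calN(\theta_\kappa,I_d)$, and define
\[
W(x)=\sum_{u\in V_L}\big(x_{u,\kappa_u}-\tfrac12-\log B\big)_+ .
\]
Given that the root bit is $1$, the coordinates are independent. The hidden ones have density $\nu_1$, and by \eqref{eq:nu} the others have density $\varphi$. So the density of $Q_\kappa$ is at least $q_Le^{-W}\varphi_\kappa$.

Under $\varphi_\kappa$, a hidden coordinate equals $1+g$ with $g\sim\calN(0,1)$. Using $t\ge1$ and $B\ge me^t$,
\[
\E\,e^{t(g+1/2-\log B)_+}\le1+e^{t^2/2+t/2}B^{-t}\le1+m^{-t}\le1+\frac1m .
\]
Thus $\E\,e^{tW}\le e$, and $\PP[W>v]\le e^{1-tv}\le1/2$. Let $G$ be $\calN(\theta_\kappa,I_d)$ conditioned on $\{W\le v\}$. It satisfies the total variation bound. Its density is at most $2\varphi_\kappa\one\{W\le v\}$, which gives the domination.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:fixed} and~\ref{thm:centroid}}\label{app:main}

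In all three proofs, once $\alpha$ and $b_0$ are chosen, we let $L$ be the largest integer such that
\begin{equation}\label{eq:L}
\beta^L(b_0+1)\le\frac\eta4\log_2(1/\alpha).
\end{equation}
By \eqref{eq:bL}, $q_L\ge\alpha^{\eta/4}$. Since $\log_2(1+\rho)\ge\rho$,
\[
\frac{\log r}{\log\beta}-1=\frac{\log(r/\beta)}{\log\beta}\ge\frac{1-\beta/r}{\log r}\ge\frac{\rho}{r\log r}=4c .
\]
By the maximality of $L$, it follows that
\[
m=r^L\ge(\beta^L)^{1+4c}\ge\Big(\frac{\eta\log_2(1/\alpha)}{4\beta(b_0+1)}\Big)^{1+4c}.
\]
We will have $b_0=O(\log\log(1/\alpha))$. For all sufficiently small $\alpha$, we then get $L\ge1$ and
\begin{equation}\label{eq:m}
\|\theta_\kappa\|_2^2=m\ge\big(\log(1/\alpha)\big)^{1+2c}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Parameters.} Let $p$ be large. Set
\[
\alpha=1/p,\qquad t=16A/\eta,\qquad v=\frac\eta4\log p,\qquad \lambda=\tfrac12\alpha^{\eta/2}.
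\]
Let $b_0$ be the least integer with $2^{b_0-2}\ge e^t(\log_2p)^2$. Since $r\le\beta^2$, \eqref{eq:L} gives $m\le(\log_2p)^2$. In particular $d$ is at most $p$ times a power of $\log p$, and the hypothesis of Lemma~\ref{lem:component} holds. With the density $\nu_1$ of that lemma, for every key,
\begin{equation}\label{eq:decomp}
Q_\kappa=\lambda G+(1-\lambda)G',\qquad \TV\big(G,\calN(\theta_\kappa,I_d)\big)\le e\,p^{-4A},
\end{equation}
where $G'$ is a probability law. The algorithm's sample size satisfies $n\le(d/\alpha)^A\le p^{3A}$.

\emph{The test.} Take $N=\lfloor\alpha^{1-\eta}n\rfloor$ challenge vectors, and note that $N\ge n_2$. Add $n-n_2$ fresh draws from $\calN(0,I_d)$. Shuffle the points and run the clustering algorithm, stopping it at its time limit. Let $\hat T$ be the set of points that receive label $2$. Accept if $\hat T$ is nonempty and at least half of its points are challenge vectors.

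\emph{Gaussian challenge.} All the points are independent standard Gaussians. The set of positions of the challenge vectors is therefore uniformly random and independent of $\hat T$. Given a nonempty $\hat T$, the expected fraction of challenge vectors in it is $N/(n-n_2+N)\le\alpha^{1-\eta}$. By Markov's inequality, the test accepts with probability at most $2\alpha^{1-\eta}$.

\emph{Challenge from $Q_\kappa$.} Fix $\kappa$. By \eqref{eq:decomp}, we may flag each challenge vector independently with probability $\lambda$, draw the flagged vectors from $G$, and draw the others from $G'$. The expected number of flags is $\lambda N\ge\alpha^{1-\eta/2}n/4$. For small $\alpha$ this is at least $2n_2$, and $n_2\ge1/\alpha$. By the Chernoff bound, there are at least $n_2$ flags except with probability $e^{-1/(4\alpha)}$.

Declare the fresh vectors to be cluster $1$ and the first $n_2$ flagged vectors to be cluster $2$. Declare the remaining challenge vectors to be outliers. Given the flags, the outliers are independent of both clusters. Replacing the law $G$ by $\calN(\theta_\kappa,I_d)$ in cluster $2$ changes the joint law by at most $e\,n\,p^{-4A}=o(1)$ in total variation. After this replacement we have an instance of \eqref{eq:model} with at most $N$ outliers. It is admissible by \eqref{eq:m}.

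The labeling is thus nontrivial with probability at least $1/10-o(1)$. Let $k_1$ and $k_2$ be its numbers of errors on clusters $1$ and $2$. A nontrivial labeling has $k_1+k_2<n_2$. The set $\hat T$ then contains exactly $k_1$ fresh vectors and at least $n_2-k_2>k_1$ challenge vectors, so the test accepts.

\emph{Conclusion.} For large $p$, the two acceptance probabilities differ by at least $1/20$. Both the running time of the test and $Nd$ are $\tilde O(p^{2A})$. Lemma~\ref{lem:pseudo} solves $\SP(s,\rho)$ in time $\tilde O(p^{2A+3})$. Since $L$ and $b_L$ are $O(\log p)$, this is $O(p^{2A+5})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Now $\alpha$ is a small constant and $p\to\infty$. Take $b_0=3$, and let $\nu_1$ be the density of $\calN(1,1/2)$. This choice is allowed because
\[
\frac{\nu_1(x)}{\varphi(x)}=\sqrt2\,e^{-x^2/2+2x-1}\le\sqrt2\,e<4 .
\]
Given that the root bit is $1$, the output of Algorithm~\ref{alg} has law exactly $G=\calN(\theta_\kappa,\Sigma)$. Here $\Sigma$ is diagonal, with entries $1/2$ at the hidden coordinates and $1$ elsewhere. Since $q_L\ge\alpha^{\eta/4}\ge\lambda$, where $\lambda=\frac12\alpha^{\eta/2}$ as before, we can write $Q_\kappa=\lambda G+(1-\lambda)G'$.

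Use the test from the previous proof. No replacement of $G$ is needed. The acceptance probabilities differ by at least
\[
\tfrac1{10}-e^{-1/(4\alpha)}-2\alpha^{1-\eta}.
\]
Choose $\alpha_0$ so that this is at least $1/20$, and so that \eqref{eq:m} and $\lambda N\ge2n_2$ hold, for all $\alpha\le\alpha_0$. Here $L$, $b_L$ and $m$ are constants, so $d=O(p)$. Lemma~\ref{lem:pseudo} gives running time $\tilde O(p^{A+3})=O(p^{A+5})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centroid}]
Use the parameters and the data set from the proof of Theorem~\ref{thm:main}, and run the algorithm to obtain a list. Then take $p$ further challenge vectors. Accept if some nonzero $\hat\theta$ in the list and some further vector $x$ satisfy
\[
\big\langle x,\hat\theta/\|\hat\theta\|_2\big\rangle\ge\sqrt m/2 .
\]
The list has at most $p^{3A}$ elements and is independent of the further vectors, given the key if there is one. For a Gaussian challenge, a union bound shows that the acceptance probability is at most $p^{3A+1}e^{-m/8}$. This is $o(1)$ by \eqref{eq:m}.

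For a challenge from $Q_\kappa$, the list contains some $\hat\theta$ with $\|\hat\theta-\theta_\kappa\|_2\le\sqrt m/2$ with probability at least $1/10-o(1)$. The angle between $\hat\theta$ and $\theta_\kappa$ is then at most $\pi/6$, so
\[
\big\langle\theta_\kappa,\hat\theta/\|\hat\theta\|_2\big\rangle\ge\tfrac{\sqrt3}2\sqrt m .
\]
Since $\lambda p\to\infty$, one of the further vectors is flagged with probability $1-o(1)$. By \eqref{eq:decomp}, and because $m\to\infty$, the first flagged vector passes the threshold with probability $1-o(1)$.

The acceptance probabilities therefore differ by at least $1/20$ for large $p$. The test runs in time $\tilde O(p^{2A+1})$, and Lemma~\ref{lem:pseudo} gives running time $\tilde O(p^{2A+4})=O(p^{2A+5})$.
\end{proof}

\section{Technical results}\label{app:tech}

Both lemmas in this section are standard.

\begin{lemma}\label{lem:search}
Suppose that a test runs in time $T\ge p$ and that its acceptance probabilities under $\Par$ and $\Unif$ differ by at least $\gamma$. Then $\SP(s,\rho)$ can be solved in time $\tilde O(pT\gamma^{-2})$.
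\end{lemma}

\begin{proof}
We first decide whether a stream of examples $(x,y)$ is \emph{planted}, meaning that it comes from $\SP(s,\rho)$, or \emph{null}, meaning that it is uniform on $\{\pm1\}^{p+1}$.

Choose a uniformly random coloring $\chi:[p]\to[s]$. Convert an example into $f\in\{\pm1\}^{r\times p}$ by setting $f(\chi(i),i)=x_i$ for $i\in[p]$ and $f(r,1)=y$. Fill the other entries with fresh uniform signs. For each run of the test, draw one uniform permutation for each row and apply it to all the examples of that run.

A null stream becomes $\Unif$. A planted stream has density $1+\rho y\prod_{i\in S}x_i$ with respect to the uniform law. It therefore becomes $\Par$ if $\chi$ is injective on $S$, which happens with probability $s!/s^s\ge e^{-s}$. Given $\chi$, different runs are independent.

Estimate the acceptance probability from $O(\gamma^{-2}\log p)$ runs, and do the same for simulated uniform examples. With probability at least $1-p^{-3}$, each estimate is accurate to within $\gamma/5$. Repeat this for $O(e^s\log p)$ colorings. Declare the stream planted if the two estimates differ by more than $\gamma/2$ for some coloring. The error probability is $O(p^{-2})$.

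Finally, for each $i\in[p]$, replace $x_i$ by a fresh uniform sign in every example. The resulting stream is null if $i\in S$ and planted otherwise. Applying the decision procedure for each $i$ recovers $S$ with probability $1-O(1/p)$.
\end{proof}

\begin{lemma}[\cite{FGKP09}]\label{lem:junta}
Let $C\ge2$. Suppose that $\SP(s,\rho)$ can be solved in time $O(p^C)$ for every fixed $s\ge2$ and $\rho\in(0,1)$. Then $s$-juntas can be learned in time $O(p^C)$ for every fixed $s$.
\end{lemma}

\begin{proof}
Write the junta as $h=\sum_S\hat h(S)\chi_S$, where $\chi_S(x)=\prod_{i\in S}x_i$. At most $2^s$ coefficients are nonzero, and all are integer multiples of $2^{-s}$. Coefficients with $|S|\le1$ can be estimated directly.

Draw independent uniform $a_j\in\{\pm1\}^p$ and $\sigma_j\in\{\pm1\}$ for $j\in[s+1]$. For each example, choose a uniform subset $I\subseteq[s+1]$. Multiply $x$ coordinatewise by $\prod_{j\in I}a_j$, and multiply the label by $\prod_{j\in I}\sigma_j$. The new example $(x',y')$ has $x'$ uniform and
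\[
\E[y'\mid x']=\sum_S\hat h(S)\chi_S(x')\,\one\{\chi_S(a_j)=\sigma_j\text{ for all }j\}.
\]
The events in the indicators are pairwise independent, and each has probability $2^{-s-1}$. A given nonzero term is therefore the only one that survives with probability at least $2^{-s-2}$. In that case the examples form a noisy parity on $S$. After correcting the sign of the labels and flipping each with probability $1/4$, its bias is $|\hat h(S)|/2\in(0,1)$.

Run the parity algorithm, within its time limit, for each of the finitely many possible sizes, signs and biases. Keep a returned set only if a direct estimate confirms that its coefficient is nonzero. After a number of repetitions depending only on $s$, all nonzero coefficients have been found with probability at least $0.9$. Their sets cover exactly the relevant coordinates. The truth table can then be read from a constant number of further examples.
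\end{proof}

\end{document}
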